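\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{enumitem}
\usepackage[hmargin=32mm,vmargin=36mm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{tw}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{twa}{Theorem A}
\newtheorem*{twb}{Theorem B}
\newtheorem*{twc}{Theorem C}
\newtheorem*{twd}{Theorem D}
\theoremstyle{definition}
\newtheorem{de}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\CAT}{\mathrm{CAT}(0)}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\E}{\mathcal E}

\begin{document}

\title[Systolic and small cancellation groups need not be CAT(0)]{Systolic groups and small cancellation groups need not be CAT(0)}
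\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an explicit HNN extension of the trefoil group acts geometrically on a three-dimensional systolic complex, has a finite $C(4)$--$T(4)$ presentation, and is not $\CAT$. We also give a finite classical $C(6)$ presentation of a group that is not $\CAT$. We then prove that the failure persists on the large scale: there are finitely presented $C(6)$ groups, hence systolic groups, and finitely presented $C(4)$--$T(4)$ groups that are not quasi-isometric to any $\CAT$ group. For this we embed a given small cancellation group into a larger one in such a way that it can be recovered, virtually, inside every group quasi-isometric to the latter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A group is $\CAT$ if it acts geometrically, that is, properly and cocompactly by isometries, on a $\CAT$ space. This notion of non-positive curvature has several combinatorial counterparts. The oldest are the small cancellation conditions $C(6)$, $C(4)$--$T(4)$ and $C(3)$--$T(6)$, modelled on the three regular tilings of the plane \cite{LS}. A more recent one, which makes sense in all dimensions, is systolicity \cite{Che,Hag,JS}. A simply connected simplicial complex is \emph{systolic} if its vertex links are flag and have no induced cycles of length $4$ or $5$, and a group is \emph{systolic} if it acts geometrically on such a complex. Groups with finite $C(6)$ presentations are systolic, see \cite{Wise} and \cite[Theorem F]{OP}.

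Much of the theory of these groups consists of combinatorial proofs of statements known for $\CAT$ groups. For instance, D.~Osajda and T.~Prytu{\l}a \cite{OP} prove a quasi-isometric version of the product decomposition of minimal displacement sets, and use it to carry W.~L\"uck's construction of classifying spaces \cite{Luck} over to systolic and small cancellation groups. This raises a basic question: \emph{are systolic groups and finitely presented small cancellation groups in fact $\CAT$?}

In many cases they are. A $2$--dimensional systolic complex is $\CAT$ when its triangles are made equilateral, and so is a $k$--systolic complex when $k$ is large compared with the dimension \cite{JS}. Finitely presented $C'(1/6)$ and $C'(1/4)$--$T(4)$ groups act geometrically on $\CAT$ cube complexes \cite{WiseCub}, and the $C(3)$--$T(6)$ condition implies $\CAT$ \cite{Duda,Gui}. To our knowledge the question has remained open for systolic groups, for $C(6)$ groups and for $C(4)$--$T(4)$ groups. We answer it in the negative for all three classes, and we show that the answer remains negative up to quasi-isometry.\medskip

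A geometric action is proper and by semisimple isometries, and these two properties pass to subgroups. We rule out all actions of this more general kind. Put
\begin{align*}
G_1&=\langle x,y,t\mid x^3=y^2,\ t(xy)t^{-1}=x^2y\rangle,\\
G_2&=\langle x,y,t\mid x^5=y^5,\ t(yx)t^{-1}=yx^{-4}\rangle.
\end{align*}

\begin{twa}[Theorem~\ref{t:systolic} and Corollary~\ref{c:virtual}]
The group $G_1$ acts freely and cocompactly on a $3$--dimensional systolic complex. No subgroup of finite index in $G_1$ acts properly by semisimple isometries on a $\CAT$ space.
\end{twa}

Dimension three is the lowest possible. The example comes from the gap between a quasi-isometric and an isometric product decomposition. The element $z=x^3$ translates each of the three lines $x^i\langle z\rangle$ by one edge, and any two of these lines bound a strip of triangles. If the strips were equilateral, then each step along $1,x,x^2,x^3$ would advance by half an edge in the direction of $z$. In a $\CAT$ space each step advances by one third. The stable letter $t$ turns this discrepancy into a contradiction. The same discrepancy can be produced in dimension two.

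\begin{twb}[Proposition~\ref{p:c4}, Theorem~\ref{t:c6} and Corollary~\ref{c:virtual}]\leavevmode
\begin{enumerate}
\item The group $G_1$ has the $C(4)$--$T(4)$ presentation
\[\langle x,y,t,u\mid x^3=y^2,\ tx=x^2u,\ uy=yt\rangle.\]
\item The group $G_2$ is the fundamental group of a finite $C(6)$ complex, and its free product with a free group has a finite $C(6)$ presentation.
\end{enumerate}
None of these groups acts properly by semisimple isometries on a $\CAT$ space.
\end{twb}

Here and below all small cancellation conditions are the classical ones, not the graphical ones. Thus, of the three Euclidean small cancellation conditions, only $C(3)$--$T(6)$ implies that the group is $\CAT$.

The obstruction in Theorems A and B is an equation between translation lengths, and such obstructions are not invariant under quasi-isometries in general. Our main result shows that these classes nevertheless differ from $\CAT$ groups on the large scale.

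\begin{twc}[Corollary~\ref{c:main}]
There exist a group with a finite $C(6)$ presentation and a group with a finite $C(4)$--$T(4)$ presentation, neither of which is quasi-isometric to a finitely generated group acting properly by semisimple isometries on a $\CAT$ space. In particular, there is a systolic group that is not quasi-isometric to any $\CAT$ group.
\end{twc}

These groups are therefore not quasi-isometric to finitely generated subgroups of $\CAT$ groups, nor, by \cite{Bri}, to groups acting properly and cellularly on $\CAT$ polyhedral complexes with finitely many shapes. The second group is also quadric \cite{Hoda} and Helly \cite{Helly}. Theorem C follows from Theorem B and an embedding theorem, which applies equally to any other obstruction carried by a subgroup and insensitive to finite index and finite kernels.

\begin{twd}[Theorem~\ref{t:embed}]
Let $G_0$ have a finite $C(6)$ \textup{(}respectively $C(4)$--$T(4)$\textup{)} presentation without proper powers. Then $G_0$ embeds into a group $G^+$ with a presentation of the same kind, such that every finitely generated group quasi-isometric to $G^+$ has a subgroup that maps with finite kernel onto a finite-index subgroup of $G_0$.
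\end{twd}

We now discuss the closest earlier results. Osajda and Prytu{\l}a \cite[Section 8.4]{OP} give a geometric action on a $3$--dimensional systolic complex that preserves no $\CAT$ metric on that complex; they expect their group to act geometrically on another $\CAT$ space. Z.~Munro and H.~Petyt \cite{MP} construct a $C(6)$ group that is not cocompactly cubulated; their group is $\CAT$. Two recent preprints construct a hyperbolic group \cite{OAIh} and an Artin group \cite{OAIa} that are not $\CAT$. The former is not shown to be systolic or to satisfy a small cancellation condition, and the latter contains $\Z^3$, so it belongs to none of our classes. All our examples contain $\Z^2$, and we do not decide whether hyperbolic systolic groups are $\CAT$.

Several of our tools are known. Comparing translation lengths in a centraliser is a standard way to exclude $\CAT$ actions, see \cite{Ger,Leeb,BH}. The systolic complex we use for the trefoil group comes from a Garside presentation, of the kind studied by M.~Soergel \cite{Soe}. The proof of Theorem D uses the extension graph of S.-h.~Kim and T.~Koberda \cite{KK}, and follows the idea, from \cite{BKS,Huang}, of recognising the points of a right-angled Artin group by cycles of flats.\medskip

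\noindent
\textbf{Organisation.} Section~\ref{sec:prelim} fixes conventions and collects the results we quote. Sections~\ref{sec:obstruction}--\ref{sec:sc} contain the proofs of Theorems A and B: first the obstruction, then the systolic complex, and then the small cancellation structures. In Section~\ref{sec:ambient} we construct the group of Theorem D. In Section~\ref{sec:qi} we study its quasi-isometries and prove Theorems C and D.

\section{Preliminaries}\label{sec:prelim}

\subsection{Systolic complexes}

A simplicial graph is \emph{$6$--large} if each of its embedded cycles of length $4$ or $5$ has a diagonal. So a connected, simply connected simplicial complex is systolic if every vertex link is a flag complex with $6$--large $1$--skeleton. An \emph{ear} on a graph $L$ is a path of length $3$ with new interior vertices, joining two vertices that are at distance at least $3$ in $L$.

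\begin{lem}\label{l:ear}
Adding ears with disjoint interiors to a $6$--large graph $L$ gives a $6$--large graph with no new triangles.
\end{lem}

\begin{proof}
An embedded cycle not contained in $L$ contains either two ears, or one ear and a path in $L$ between its ends. Its length is thus at least $6$.
\end{proof}

\subsection{Small cancellation}

By a \emph{$2$--complex} we mean a connected complex whose $2$--cells are polygons attached along immersed closed edge paths. An \emph{occurrence} of a non-trivial edge path is a way of reading it along the boundary of a $2$--cell; it is specified by the cell, a starting vertex of the polygon and a direction. A \emph{piece} is a path with at least two occurrences. A $2$--complex is $C(p)$ if no boundary of a $2$--cell is a concatenation of fewer than $p$ pieces, and it is $T(4)$ if no vertex link contains a triangle.

A presentation $\langle S\mid R\rangle$ satisfies these conditions if its presentation complex does. The link of that complex has vertex set $S\sqcup S^{-1}$, and an edge joining $a^{-1}$ to $b$ for each subword $ab$ of a cyclic relator. Our convention excludes relators that are proper powers, and otherwise agrees with the one in \cite{LS}. We will use two elementary observations.

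\begin{rem}\label{r:marks}
(1) Suppose that $p$ points, called \emph{marks}, are chosen on the boundary polygon of a $2$--cell so that no occurrence of a piece contains two of them. Then this boundary is not a concatenation of fewer than $p$ pieces.

(2) Identifying all vertices of a finite $2$--complex $X$ does not change the pieces. Hence if $X$ is $C(6)$, then $\pi_1(X)*F$ has a finite $C(6)$ presentation for a finitely generated free group $F$.
\end{rem}

\begin{tw}[Greendlinger's Lemma, {\cite[Theorem 9.4]{MW}}]\label{t:green}
Let $D$ be a minimal area disc diagram for a non-empty cyclically reduced word over a $C(6)$ \textup{(}respectively $C(4)$--$T(4)$\textup{)} presentation. Then $D$ is a single $2$--cell, or it contains at least two \emph{shells}. A shell is a $2$--cell whose boundary is the concatenation of a subpath of $\partial D$, its \emph{outer path}, and of at most three \textup{(}respectively two\textup{)} pieces.
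\end{tw}

\subsection{Isometries of \texorpdfstring{$\CAT$}{CAT(0)} spaces}

The \emph{translation length} of an isometry $g$ of a $\CAT$ space $Y$ is $|g|=\inf_{w\in Y}d(w,gw)$, and $\Min(g)$ is the set where the infimum is attained. The isometry is \emph{semisimple} if $\Min(g)\neq\emptyset$, and \emph{hyperbolic} if moreover $|g|>0$. In a proper action by semisimple isometries every element of infinite order is hyperbolic, and it remains so on the completion of $Y$. Geometric actions are by semisimple isometries \cite[II.6.10]{BH}.

\begin{prop}[{\cite[II.6.2 and II.6.8]{BH}}]\label{p:BH}
Let $g$ be an isometry of a complete $\CAT$ space.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The restriction of $g$ to a non-empty closed convex invariant subset has the same translation length as $g$, and it is hyperbolic if $g$ is.
\item If a non-zero power of $g$ is hyperbolic, then so is $g$.
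\item If $g$ is hyperbolic, then $\Min(g)$ is closed and convex and splits as $Y'\times\R$, with $g$ acting trivially on $Y'$ and translating $\R$ by $|g|$. Every isometry commuting with $g$ preserves $\Min(g)$ and acts on it as the product of an isometry of $Y'$ and a translation of $\R$.
\end{enumerate}
\end{prop}

\subsection{Quasi-isometries}

We write $N_\rho(W)$ for the closed $\rho$--neighbourhood of a subset $W$. Recall that for subgroups $K,K'$ of a finitely generated group the set $N_\rho(K)\cap N_\rho(K')$ lies in a bounded neighbourhood of $K\cap K'$. In particular, if $K\subset N_\rho(K')$ then $K\cap K'$ has finite index in $K$.

\begin{tw}[{\cite{DS}, \cite[Theorem 4.1]{BDM}}]\label{t:BDM}
Let a finitely generated group $G$ be hyperbolic relative to an infinite finitely generated subgroup $V$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The subgroup $V$ is undistorted, and for distinct cosets $gV$, $g'V$ the diameter of $N_\rho(gV)\cap N_\rho(g'V)$ is bounded in terms of $\rho$ only.
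\item If $V$ is not hyperbolic relative to any collection of proper subgroups, then the image of a quasi-isometric embedding $V\to G$ lies in the $\kappa$--neighbourhood of a left coset of $V$, where $\kappa$ depends only on the constants of the embedding.
\end{enumerate}
\end{tw}

\section{Translation lengths in a centraliser}\label{sec:obstruction}

In this section we prove that $G_1$ and $G_2$ are not $\CAT$, in a form that allows for finite index and finite kernels.\medskip

Let $H_{k,l}=\langle x,y\mid x^k=y^l\rangle$ and let $z=x^k$. The element $z$ is central. Let $\tau\colon H_{k,l}\to\mathbb Q$ be the homomorphism with $\tau(x)=1/k$ and $\tau(y)=1/l$. The groups $G_1$ and $G_2$ are HNN extensions of $H_{3,2}$ and $H_{5,5}$ over infinite cyclic subgroups. Hence they contain these groups and are torsion-free.

\begin{lem}\label{l:formula}
Let $H_{k,l}$ act by isometries on a complete $\CAT$ space so that $z$ is hyperbolic. Then for all $h\in H_{k,l}$ and $m\in\Z$ we have
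\[|hz^m|^2-|h|^2=\big(2m\tau(h)+m^2\big)\,|z|^2.\]
\end{lem}

\begin{proof}
By Proposition~\ref{p:BH}(iii), the element $h$ acts on $\Min(z)=Y'\times\R$ as the product of an isometry $h'$ and the translation by a number $\theta(h)$. The map $\theta$ is a homomorphism with $\theta(z)=|z|$, so $\theta=|z|\tau$. By Proposition~\ref{p:BH}(i) we get $|h|^2=|h'|^2+\tau(h)^2|z|^2$. Replacing $h$ with $hz^m$ leaves $h'$ unchanged and adds $m$ to $\tau(h)$.
\end{proof}

\begin{prop}\label{p:obstruction}
The element $z$ is not hyperbolic in any isometric action of $G_1$ or $G_2$ on a complete $\CAT$ space.
\end{prop}

\begin{proof}
Suppose that it is. In $G_1$ let $h=(yx)^{-1}$, so that $\tau(h)=-\frac56$. We have $hz^2=x^2y$, which is conjugate to $xy$ and hence to $h^{-1}$. Therefore $|hz^2|=|h|$. However, Lemma~\ref{l:formula} gives $|hz^2|^2-|h|^2=\frac23|z|^2>0$.

In $G_2$ let $h=yx$, so that $\tau(h)=\frac25$. Now $hz^{-1}=yx^{-4}$ is conjugate to $h$, whereas $|hz^{-1}|^2-|h|^2=\frac15|z|^2>0$.
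\end{proof}

\begin{cor}\label{c:virtual}
Let $K$ be a group that maps with finite kernel onto a finite-index subgroup of $G_1$ or $G_2$. Then $K$ does not act properly by semisimple isometries on a $\CAT$ space.
\end{cor}

\begin{proof}
Let $\bar K\leqslant G_i$ be the image of $K$, and let $d$ be its index. Suppose that $K$ has such an action, and pass to the completion of the space. The fixed point set $Y$ of the finite kernel is non-empty, closed, convex and $K$--invariant \cite[II.2.8]{BH}. By Proposition~\ref{p:BH}(i), all non-trivial elements of $\bar K$ act on $Y$ as hyperbolic isometries.

Consider the induced action of $G_i$ on $Y^d$. Choose $m\geqslant1$ such that $z^m$ lies in all conjugates of $\bar K$. Then $z^m$ preserves each factor of $Y^d$ and acts on it as one of its conjugates acts on $Y$. Hence $z^m$ is hyperbolic on $Y^d$, and so is $z$ by Proposition~\ref{p:BH}(ii). This contradicts Proposition~\ref{p:obstruction}.
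\end{proof}

\section{The systolic complex}\label{sec:systolic}

The goal of this section is the following theorem, which together with Corollary~\ref{c:virtual} gives Theorem A.

\begin{tw}\label{t:systolic}
The group $G_1$ acts freely and cocompactly on a $3$--dimensional systolic complex.
\end{tw}

Write $H=H_{3,2}$. Let $Z$ be the flag complex on the Cayley graph of $H$ with respect to $\{x,x^2,y,z\}$. It is simply connected, since the three triangular relations $x\cdot x=x^2$, $x\cdot x^2=z$ and $y\cdot y=z$ give a presentation of $H$ on these generators. Let $L$ be the $1$--skeleton of the link of the vertex $1$.

\begin{lem}\label{l:link}
The graph $L$ is $6$--large and its largest cliques have three vertices. For $i\in\{1,2\}$, the distances in $L$ from $y^{-1}$ to $x^i$ and from $x^{-i}$ to $y$ are at least $3$.
\end{lem}

\begin{proof}
Let $L_x$ be the subgraph spanned by $x^{\pm1},x^{\pm2},x^{\pm3}$. Distinct vertices $x^i,x^j$ are adjacent exactly when $|i-j|\leqslant3$. Hence the largest cliques of $L_x$ have three vertices, and $z=x^3$ is at distance $3$ from $z^{-1}$. In any embedded cycle of $L_x$ the two neighbours of the vertex with the largest exponent are adjacent, so $L_x$ is $6$--large.

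Looking at $H/\langle z\rangle=\Z/3*\Z/2$ we see that $y^{\pm1}$ is not adjacent to $x^{\pm1}$ or $x^{\pm2}$. Therefore $L$ is the union of $L_x$ and the ear $(z,y,y^{-1},z^{-1})$, and the first assertion follows from Lemma~\ref{l:ear}. The neighbours of $y^{-1}$ are $y$ and $z^{-1}$, and neither is equal or adjacent to $x$ or $x^2$. The case of $y$ and $x^{-i}$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:systolic}]
For $i\in\{1,2\}$ let $\ell_i$ be the bi-infinite edge path
\[\ldots,\ 1,\ x^i,\ x^iy,\ x^iyx^i,\ \ldots\]
in $Z$. It is embedded, as its vertices have distinct images in $\Z/3*\Z/2$, and the element $x^iy$ shifts it by two edges. By Lemma~\ref{l:link}, the two neighbours in $\ell_i$ of any of its vertices are at distance at least $3$ in the link of that vertex.

The complex $G_1\times_HZ$ is a disjoint union of copies of $Z$, indexed by the vertices of the Bass--Serre tree of $G_1$. The element $x^2y=t(xy)t^{-1}$ shifts both $\ell_2$ and $t\ell_1$ by two edges. Join these lines by an $\langle x^2y\rangle$--invariant strip consisting of a single row of triangles, and add the translates of this strip indexed by $G_1/\langle x^2y\rangle$. Call the resulting complex $X$.

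The strips correspond to the edges of the Bass--Serre tree. Hence $X$ is a simply connected simplicial complex, and $G_1$ acts on it freely and cocompactly. Each vertex of a strip lies in three of its triangles. Thus every vertex link of $X$ is obtained from a vertex link of $Z$ by adding finitely many ears. By Lemmas~\ref{l:ear} and~\ref{l:link} the complex $X$ is systolic of dimension $3$.
\end{proof}

\section{Small cancellation structures}\label{sec:sc}

In this section we complete the proof of Theorem B.

\subsection{The \texorpdfstring{$C(4)$--$T(4)$}{C(4)-T(4)} presentation}

\begin{prop}\label{p:c4}
The group $G_1$ has the $C(4)$--$T(4)$ presentation
\[\langle x,y,t,u\mid x^3y^{-2},\ txu^{-1}x^{-2},\ uyt^{-1}y^{-1}\rangle.\]
\end{prop}

\begin{proof}
Eliminating $u=x^{-2}tx$ turns the last relation into $txy=x^2yt$, so the group is $G_1$. In the link, $x$ and $x^{-1}$ are joined by three edges, and each of the pairs
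\[\{y,y^{-1}\},\ \{x,y\},\ \{x^{-1},y^{-1}\},\ \{x,t^{\pm1}\},\ \{y^{-1},t^{\pm1}\},\ \{x^{-1},u^{\pm1}\},\ \{y,u^{\pm1}\}\]
is joined by one edge. There are no other edges. The link is bipartite, with parts $\{x,y^{-1},u,u^{-1}\}$ and $\{x^{-1},y,t,t^{-1}\}$, which gives $T(4)$. The list also shows that the only pieces of length two are $x^{\pm2}$. Since $x^3$ occurs once, there are no longer pieces. Hence each relator needs four pieces.
\end{proof}

\subsection{The \texorpdfstring{$C(6)$}{C(6)} complex}

\begin{tw}\label{t:c6}
The group $G_2$ is the fundamental group of a finite $C(6)$ complex.
\end{tw}

We begin with a complex for $H_{5,5}$. Divide the annulus $\R/6\Z\times[0,3]$ into three rows $\R/6\Z\times[j,j+1]$, where $j\in\{0,1,2\}$. Divide row $j$ into six unit squares, called \emph{bricks}, by the segments $\{a\}\times[j,j+1]$ with $a\in\Z+j/2$, called \emph{verticals}. Let $M$ be the quotient of the annulus by the identifications
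\[(a,0)\sim(a+\tfrac65,0),\qquad(a,3)\sim(a+\tfrac65,3).\]
Then $\pi_1(M)=H_{5,5}$, where $x$ and $y$ are the bottom and the top circle of $M$, oriented to the right and joined by $\{0\}\times[0,3]$. Subdivide the four horizontal circles into edges of length $\frac1{20}$, and each vertical into two halves. Set $\sigma=\frac15$ on the bottom and top circles, and $\sigma=\frac12$ on the two inner ones. On each circle the ends of the verticals lie in $\sigma\Z$.

We define two closed edge paths $\gamma_+$ and $\gamma_-$ based at $(0,0)$. Each goes up through the three rows and then down through them, using the verticals with the following horizontal coordinates (see Figure~\ref{f:wall}).
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccc|ccc}
&\multicolumn{3}{c|}{\text{up}}&\multicolumn{3}{c}{\text{down}}\\
\text{row}&0&1&2&2&1&0\\\hline
\gamma_+&0&\frac12&1&0&\frac12&1\\
\gamma_-&0&-\frac12&-1&-3&-\frac72&-4
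\end{array}
\]
Each vertical is followed by a horizontal segment, called a \emph{run}. The runs of $\gamma_+$ go to the right and have length $\sigma$. The runs of $\gamma_-$ go to the left and have length $1-\sigma$. This is consistent with the table, since on the outer circles we have $1+\frac15\sim0$, $-1-\frac45\sim-3$ and $-4-\frac45\sim0$. The dimensions of the annulus were chosen so that both paths close up and
\begin{equation}\label{e:once}
\text{the path $\gamma_-$ passes through each vertical at most once.}
\end{equation}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.15]
\foreach \j in {0,1,2,3} \draw[gray] (-5.3,\j)--(1.8,\j);
\foreach \a in {-5,...,1} {
\draw[gray] (\a,0)--(\a,1);
\draw[gray] (\a+0.5,1)--(\a+0.5,2);
\draw[gray] (\a,2)--(\a,3);
\node[below] at (\a,-0.05) {\small $\a$};}
\draw[very thick,->] (0.04,0)--(0.04,1)--(0.46,1)--(0.46,2)--(1,2)--(1,3)--(1.2,3);
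\draw[very thick,->] (0,3)--(0,2.05)--(0.55,2.05)--(0.55,1)--(1,1)--(1,0)--(1.2,0);
\draw[very thick,dashed,->] (-0.04,0)--(-0.04,1)--(-0.5,1)--(-0.5,2)--(-1,2)--(-1,3)--(-1.8,3);
\draw[very thick,dashed,->] (-3,3)--(-3,2)--(-3.5,2)--(-3.5,1)--(-4,1)--(-4,0)--(-4.8,0);
\end{tikzpicture}
\caption{The two halves of $\gamma_+$ (solid) and of $\gamma_-$ (dashed), drawn in the strip $\R\times[0,3]$.}\label{f:wall}
\end{figure}

\begin{lem}\label{l:loops}
The loops $\gamma_+$ and $\gamma_-$ represent $yx$ and $yx^{-4}$ respectively.
\end{lem}

\begin{proof}
The halves of $\gamma_+$ lift to paths in $\R\times[0,3]$ from $(0,0)$ to $(\frac65,3)$ and from $(0,3)$ to $(\frac65,0)$. Hence $\gamma_+$ represents $yx$. The halves of $\gamma_-$ lift to paths from $(0,0)$ to $(-\frac95,3)$ and from $(-3,3)$ to $(-\frac{24}5,0)$. Slide their common point in $M$ along the top circle by $3$ to the right. We get paths from $(0,0)$ to $(\frac65,3)$ and from $(0,3)$ to $(-\frac{24}5,0)$, so $\gamma_-$ represents $yx^{-4}$.
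\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:c6}]
Cut the cycle $\gamma_+$ at the midpoints of its runs into consecutive paths $\alpha_1,\ldots,\alpha_6$. Cut $\gamma_-$ at the midpoints of its verticals into consecutive paths $\beta_1,\ldots,\beta_6$. For $i\in\Z/6$ add to $M$ an edge $t_i$ from the initial vertex of $\alpha_i$ to that of $\beta_i$, and a $2$--cell with boundary $\alpha_it_{i+1}\beta_i^{-1}t_i^{-1}$. Call the resulting complex $X$. The six new cells form an annulus between $\gamma_+$ and $\gamma_-$, so $\pi_1(X)\cong G_2$ by Lemma~\ref{l:loops}. We check the $C(6)$ condition.\smallskip

\emph{The new cells.} The edge $t_i$ has two occurrences, which extend to $\alpha_{i-1}t_i\beta_{i-1}^{-1}$ and to $\alpha_i^{-1}t_i\beta_i$. Since $\gamma_+$ and $\gamma_-$ do not backtrack, no piece properly contains $t_i^{\pm1}$. So it suffices to show that $\alpha_i$ and $\beta_i$ are not pieces.

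The path $\alpha_i$ goes right, along a whole vertical, and right again. It does not occur on a brick, whose two horizontal sides are traversed in opposite directions. It does not occur in $\beta_j^{\pm1}$, which contains no whole vertical, or in $\alpha_j^{-1}$, which goes left. It does not occur in $\alpha_j$ for $j\neq i$, because $\gamma_+$ crosses each row once in each direction.

The path $\beta_i$ consists of half a vertical, a leftward run, and half of another vertical. It does not occur on a brick, since the run has length less than $1$. It does not occur in $\alpha_j^{\pm1}$, which has only one vertical part, or in $\beta_j^{-1}$, which goes right. By \eqref{e:once} it does not occur in $\beta_j$ for $j\neq i$.\smallskip

\emph{The bricks.} We put six marks on the boundary of a brick $B$. On each horizontal side we mark the two points at distance $3\sigma/4$ from its ends. Let $e$ be a vertical side. The path $\gamma_-$ passes through $e$ at most once, and if it does, then it arrives from the right and leaves to the left. Hence $\gamma_-$ turns around at most one of the two corners of $B$ at the ends of $e$. We put a mark in the interior of a half of $e$ that does not end at such a corner.

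Consider an occurrence on $B$ of a piece $P$. We show that it contains at most one mark.

Suppose first that $P$ is horizontal. Then it lies in a side $J$ of $B$, and another occurrence lies in a side or a run $J'$. Lift $J$ and $J'$ to intervals in $\R$ so that the two occurrences agree. These intervals have ends in $\sigma\Z$ and length at most $1$. They are different, because runs are shorter than $1$ and different horizontal sides have different images in $M$. Therefore $J'$ misses all points of $J$ at distance less than $\sigma$ from one of its ends, and so $P$ misses one of the two marks of $J$.

If $P$ is contained in a vertical side there is nothing to prove. In the remaining case $P$ turns around a corner of $B$, at an end of a vertical side $e$. The other brick containing $e$ turns the opposite way there. Hence $P$ is a subpath of some $\alpha_i^{\pm1}$ or $\beta_i^{\pm1}$. In the first case $P$ extends beyond $e$ by at most $\sigma/2$, so it contains no horizontal mark. In the second case $P$ consists of a half of $e$, which is unmarked by our choice, and of a horizontal segment of length at most $1-\sigma$ issuing from the corner. This segment contains at most one mark. The theorem now follows from Remark~\ref{r:marks}(1).
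\end{proof}

\section{An ambient small cancellation group}\label{sec:ambient}

In this section we construct the group of Theorem D. We first embed $G_0$ into a group $Q$ acting on a tiled surface. We then encode the tiling in the commutation relations of a right-angled Artin group. Finally we attach surfaces along its generators, in order to make them visible to quasi-isometries.\medskip

Throughout, let $\langle S\mid R\rangle$ be a finite presentation of $G_0$ that is $C(6)$ or $C(4)$--$T(4)$. A generator that occurs exactly once in $R$ can be deleted together with its relator. So we may assume that every letter occurring in $R$ is a piece.

\subsection{A quotient of a surface group}

Write $S=\{s_5,\ldots,s_{n-1}\}$, where $n=|S|+5$, and put $N=2n+4$. Take new letters $a_1,\ldots,a_n$ and, in the spirit of the Rips construction \cite{Rips}, define
\[r=a_1^2a_2^2\cdots a_n^2,\qquad w_j=(a_1a_3)^ja_1a_4a_3,\qquad D_i=a_i\,w_{iN+1}w_{iN+2}\cdots w_{iN+N}\,a_i,\]
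\begin{equation}\label{e:Q}
Q=\langle S,a_1,\ldots,a_n\mid R,\ r,\ D_is_i^{-1}\ (5\leqslant i\leqslant n-1)\rangle.
\end{equation}
The elements $a_1,\ldots,a_n$ generate $Q$. Let $\Theta$ be the corresponding Cayley graph.

\begin{lem}\label{l:Q}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item In the presentation \eqref{e:Q}, every piece in $r$ is a single letter, and every piece in $D_is_i^{-1}$ contains at most one letter $a_4^{\pm1}$. The presentation is $C(6)$, respectively $C(4)$--$T(4)$, if $\langle S\mid R\rangle$ is.
\item The natural map $G_0\to Q$ is injective.
\item The graph $\Theta$ has girth $2n$, and its cycles of length $2n$ are exactly those labelled by $r$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The two-letter subwords $a_ja_j$ and $a_ja_{j+1}$ of the cyclic word $r$, with indices modulo $n$, are distinct and occur in no other relator. A subword of the cyclic word $D_is_i^{-1}$ with two letters $a_4$ contains $a_is_i^{-1}$ or some $a_4a_3(a_1a_3)^ja_1a_4$, and each of these words occurs only once. So the new relators need at least $2n$ pieces, and the relators in $R$ acquire no new pieces. The link consists of the old link, a bipartite graph on the letters $a_j^{\pm1}$, and the disjoint edges $\{s_i,a_i\}$ and $\{s_i^{-1},a_i^{-1}\}$ between the two. Thus it has no new triangles.

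(ii) By (i), the outer path of a shell contains at least $2n-3$ letters $a_j^{\pm1}$ if the shell is labelled by $r$, and at least $N-3>2n$ such letters if it is labelled by $D_is_i^{-1}$. Suppose that a word in $S^{\pm1}$ is trivial in $Q$ but not in $G_0$, and choose a cyclically reduced one of least area. By Theorem~\ref{t:green} its diagram is a single cell labelled by $R$, or has a shell labelled by $R$. The former is impossible, and in the latter case removing the shell gives an example of smaller area.

(iii) Consider a minimal diagram for a non-empty cyclically reduced word of length at most $2n$ in the letters $a_j^{\pm1}$. By the count in (ii), every shell is labelled by $r$, and two shells would contribute at least $4n-6>2n$ letters. Hence the diagram is a single cell, which must be labelled by $r$.
\end{proof}

Let $\Delta$ be the graph obtained by subdividing each edge of $\Theta$ into three. Its girth is $6n$. We call its cycles of length $6n$ \emph{faces}. By Lemma~\ref{l:Q}(iii) the group $Q$ acts freely and transitively on the set of faces.

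\begin{lem}\label{l:faces}
Any two faces of $\Delta$ are joined by a sequence of faces in which consecutive ones share a path of length $3$. The group $\Aut(\Delta)$ acts on the set of faces with finite stabilisers.
\end{lem}

\begin{proof}
Filling the faces with discs gives a connected cover of the presentation complex of $\langle a_1,\ldots,a_n\mid r\rangle$, which is a closed surface. So every edge of $\Theta$ lies in exactly two faces, and any two faces are joined by a sequence of faces in which consecutive ones share an edge of $\Theta$. An automorphism fixing a face pointwise therefore fixes the neighbouring faces pointwise, and hence is trivial.
\end{proof}

\subsection{The groups \texorpdfstring{$V$ and $G$}{V and G}}

Let $A$ be the right-angled Artin group on $\Delta$: its generators are the vertices of $\Delta$, and adjacent vertices commute. The action of $Q$ on $\Delta$ defines the semidirect product $V=A\rtimes Q$.

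Let $o$ be the vertex of $\Theta$ corresponding to the identity. Let $b_i,c_i$ be the subdivision vertices on the edge labelled $a_i$ that starts at $o$, in this order. The set $T=\{o,b_1,c_1,\ldots,b_n,c_n\}$ contains one vertex from each $Q$--orbit, and $V$ is obtained from $Q$ by adding the generators $T$ and the relators
\begin{equation}\label{e:V}
[o,b_i],\qquad[b_i,c_i],\qquad[c_i,a_ioa_i^{-1}]\qquad(1\leqslant i\leqslant n).
\end{equation}

\begin{de}\label{d:G}
For $v\in T$ let $F_v=\langle f_1,f_2,f_3,f_4\rangle$ be a copy of the fundamental group of the orientable surface of genus $2$ with one boundary component. The group $G$ is obtained by amalgamating $V$ with all the groups $F_v$ along $v=[f_1,f_2][f_3,f_4]$.
\end{de}

Thus $G_0\leqslant Q\leqslant V\leqslant G$.

\begin{prop}\label{p:Gc4}
If $\langle S\mid R\rangle$ is $C(4)$--$T(4)$, then $G$ has a finite $C(4)$--$T(4)$ presentation.
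\end{prop}

\begin{proof}
Introduce generators $d_i=a_i^{-1}c_ia_i$. Then $G$ is presented by adding to \eqref{e:Q} the relators
\[[o,b_i],\qquad[b_i,c_i],\qquad c_ia_id_i^{-1}a_i^{-1},\qquad[d_i,o],\qquad v^{-1}[f_1,f_2][f_3,f_4].\]
Each of their two-letter subwords occurs once, so the pieces in them are single letters. The letters $a_i$ were pieces already. This gives $C(4)$.

The last relator adds to the link a path of length $9$ from $v$ to $v^{-1}$, which lies in no triangle. Apart from these paths, the neighbours of the new vertices are as follows: $b_i^{\pm1}$ and $d_i^{\pm1}$, with $1\leqslant i\leqslant n$, for $o^{\pm1}$; then $o^{\pm1}$ and $c_i^{\pm1}$ for $b_i^{\pm1}$; then $b_i^{\pm1}$ and $a_i$ for $c_i^{\pm1}$; and $o^{\pm1}$ and $a_i^{-1}$ for $d_i^{\pm1}$. In each case the neighbours are pairwise non-adjacent. This gives $T(4)$.
\end{proof}

In the $C(6)$ case the commutators have to be realised by hexagons.

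\begin{prop}\label{p:Gc6}
If $\langle S\mid R\rangle$ is $C(6)$, then $G$ is the fundamental group of a finite $C(6)$ complex.
\end{prop}

\begin{proof}
Regard $Q\backslash\Delta$ as the directed graph on $T$ with edges $o\to b_i\to c_i\to o$. For each $v\in T$ take an oriented subdivided circle $\Lambda_v$, an arc $I_v\subset\Lambda_v$ and a vertex $m_v\notin I_v$. For each edge $\varepsilon$ of $Q\backslash\Delta$ at $v$ choose an edge $e_\varepsilon$ in the interior of $I_v$. We choose these edges pairwise disjoint, and so that those with $\varepsilon$ entering $v$ precede those with $\varepsilon$ leaving $v$. Let $*$ be a vertex of $I_o$ between these two groups of edges.

Let $\Lambda$ be the graph obtained from the circles by identifying the two copies of each $e_\varepsilon$, respecting orientations. Call the remaining edges of $\Lambda_v$ \emph{private}. Let $\hat a_i$ be the positively oriented loop at $*$ that follows $I_o$, $I_{b_i}$, $I_{c_i}$ and $I_o$ again, changing arcs along their common edges. It passes once through the common edge of $I_{b_i}$ and $I_{c_i}$, which we call its \emph{middle edge}. For a positive word $w$ in the letters $a_i$ let $\hat w$ be the corresponding concatenation of loops. We build a complex $X$ by attaching to $\Lambda$:
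\begin{enumerate}[label=(\alph*)]
\item a loop at $*$ for each element of $S$, and $2$--cells along the relators in $R$;
\item $2$--cells along $\hat r$ and along the paths $\hat D_is_i^{-1}$;
\item for each edge $\varepsilon$ from $v$ to $v'$, a $2$--cell along $UeU'(U'eU)^{-1}$, where $e=e_\varepsilon$, and $eU$ and $eU'$ are the loops going once around $\Lambda_v$ and $\Lambda_{v'}$;
\item for each $v$, four loops $f_1,\ldots,f_4$ at $m_v$ and a $2$--cell along $\Lambda_v^{-1}[f_1,f_2][f_3,f_4]$, where $\Lambda_v$ is read from $m_v$.
\end{enumerate}
The paths $U$ and $U'$ begin and end with private edges, so all attaching maps are immersions.

The union of the arcs $I_v$ is homotopy equivalent to $Q\backslash\Delta$, and the loops $\hat a_i$ form a basis of its fundamental group. We extend it to a basis of $\pi_1(\Lambda)$ by the circles $\Lambda_v$, where $\Lambda_{b_i}$ and $\Lambda_{c_i}$ are joined to $*$ by initial segments of $\hat a_i$. A cell (c) says that $eU$ and $eU'$ commute. In this basis the cells (c) therefore give the relators \eqref{e:V}, and $\pi_1(X)\cong G$.

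We now check $C(6)$. The cells (a) have the same pieces as in $\langle S\mid R\rangle$. In a cell (d) no piece contains two of the eight edges $f_j^{\pm1}$.

In the cell $\hat r$ mark all middle edges, and in $\hat D_is_i^{-1}$ mark the middle edges of the loops $\hat a_4$. Let $P$ be a subpath containing two marks. If $P$ contains $s_i^{\pm1}$, then it occurs once. Otherwise $P$ contains private edges of at least three circles, so it can occur only in cells (b). Its occurrences then give distinct occurrences, in \eqref{e:Q}, of the word spelled by its middle edges. By Lemma~\ref{l:Q}(i) the path $P$ is not a piece.

In a cell (c) mark the first edge, the edge $e$ and the last edge of each of the paths $UeU'$ and $U'eU$. Up to inversion, a subpath with two marks contains one of the paths $Ue$, $eU$, $U'e$, $eU'$, or one of the two subpaths of length $2$ at which the boundary reverses its orientation in $\Lambda$. Such a reversal takes place only in cells (c). It happens at an endpoint of $e$, and this vertex determines the cell and the position in it. The other four paths go once around a circle. All occurrences of positively oriented paths going once around $\Lambda_v$ are the following: two for each edge $\varepsilon$ at $v$, starting at the two endpoints of $e_\varepsilon$, and one starting at $m_v$. These starting points are distinct, so none of these paths is a piece. We conclude by Remark~\ref{r:marks}(1).
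\end{proof}

\section{Quasi-isometries of the ambient group}\label{sec:qi}

In this section we show that the graph $\Delta$ can be recovered from the large-scale geometry of the group $G$ of Definition~\ref{d:G}, and we deduce the following.

\begin{tw}\label{t:rigid}
Every finitely generated group quasi-isometric to $G$ has a subgroup that maps with finite kernel onto a finite-index subgroup of $Q$.
\end{tw}

\subsection{Standard lines}

A \emph{standard line} is a coset $g\langle v\rangle$ with $g\in G$ and $v\in T$. Our first goal is to show that quasi-isometries preserve standard lines.

\begin{lem}\label{l:relhyp}
The group $V$ is one-ended and is not hyperbolic relative to any collection of proper subgroups. The group $G$ is one-ended and hyperbolic relative to $V$, and $V$ is malnormal in $G$.
\end{lem}

\begin{proof}
In a relatively hyperbolic group every subgroup isomorphic to $\Z^2$ is conjugate into a peripheral subgroup, and the peripheral subgroups form an almost malnormal collection. Suppose that $V$ is relatively hyperbolic. Each edge of $\Delta$ gives a subgroup $\Z^2$, and $\Delta$ is connected, so $A$ lies in a single conjugate of a peripheral subgroup. As $A$ is infinite and normal, that subgroup is $V$. It follows that $V$ does not split over a finite subgroup, so it is one-ended by Stallings' theorem.

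Let $G$ act on a tree without inversions and with finite edge stabilisers. Then $V$ fixes a vertex, and this is the only vertex fixed by $v\in T$. The group $F_v$ has no free splitting in which its boundary element is elliptic, so it fixes the same vertex. Hence $G$ is one-ended.

The group $F_v$ is hyperbolic relative to $\langle v\rangle$, so $G$ is hyperbolic relative to $V$ by the combination theorem \cite[Theorem 0.1]{Dah} and \cite[Corollary 1.14]{DS}. Finally, $\langle v\rangle$ is malnormal in $F_v$. Hence no non-trivial element of $G$ fixes two vertices of type $V$ in the Bass--Serre tree of Definition~\ref{d:G}.
\end{proof}

\begin{prop}\label{p:lines}
Every quasi-isometry $\phi\colon G\to G$ maps each standard line to within Hausdorff distance $\kappa$ of a standard line, where $\kappa$ depends only on the constants of $\phi$.
\end{prop}

\begin{proof}
Attach to a finite presentation complex of $V$ the compact surfaces with fundamental groups $F_v$, along the loops $v\in T$. Let $Y$ be the universal cover of the resulting space, with a $G$--invariant length metric, and regard $\phi$ as a quasi-isometry of $Y$. The space $Y$ is a tree of \emph{blocks}, which cover the complex of $V$, and \emph{sheets}, which cover the surfaces. The boundary lines of the sheets correspond to the standard lines. Choosing cusped hyperbolic structures, we identify each sheet with $\mathbb H^2$ minus a family of open horoballs with disjoint closures.

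Apply Theorem~\ref{t:BDM} to $\phi$ and to a quasi-inverse. We get a permutation $B\mapsto B^\phi$ of the blocks such that the Hausdorff distance between $\phi(B)$ and $B^\phi$ is bounded in terms of the constants of $\phi$.

Fix a block $B$. For the other blocks $B'$ the sets $B'\cap N_\rho(B)$ have uniformly bounded diameter. Since $V$ is one-ended and acts cocompactly on a block, we obtain the following.
\begin{itemize}
\item[$(*)$] For every $\rho$ there is $\rho'\geqslant\rho$ such that any two points of a block $B'\neq B$ that lie outside $N_{\rho'}(B)$ are joined by a path in $B'\setminus N_\rho(B)$.
\end{itemize}
For blocks $B',B''\neq B$ write $B'\sim_BB''$ if for every $\rho$ there is a path from $B'$ to $B''$ avoiding $N_\rho(B)$. By $(*)$ this is an equivalence relation, and $\phi$ carries $\sim_B$ to $\sim_{B^\phi}$.

For a boundary line $\ell\subset B$ of a sheet, let $\mathcal B_\ell$ be the set of blocks that lie beyond this sheet in the tree, as seen from $B$. We claim that the sets $\mathcal B_\ell$ are the classes of $\sim_B$. Blocks in different sets $\mathcal B_\ell$ are separated by $B$. So it suffices to show that $B'\sim_BB''$ whenever $B',B''\neq B$ are adjacent to a common sheet $\Sigma$.

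Given $\rho$, take $\rho'$ as in $(*)$. If $\Sigma$ is adjacent to $B$, then $\Sigma\cap N_{\rho'}(B)$ lies in a closed horoball $\mathcal H\subset\mathbb H^2$ concentric with the horocycle $\Sigma\cap B$. Otherwise every path from $B$ to $\Sigma$ passes through one and the same block different from $B$, so $\Sigma\cap N_{\rho'}(B)$ is bounded and lies in a closed ball $\mathcal H$. In both cases $\mathbb H^2\setminus\mathcal H$ contains a path from the horocycle $\Sigma\cap B'$ to the horocycle $\Sigma\cap B''$. This path meets finitely many of the removed horoballs. For each of them in turn, use $(*)$ to replace the part between the first entry and the last exit by a path in the adjacent block. The resulting path in $Y$ avoids $N_\rho(B)$, which proves the claim.

Thus $\phi$ carries $\mathcal B_\ell$ to $\mathcal B_{\ell'}$ for some line $\ell'\subset B^\phi$. By cocompactness, every point of $\ell$ is at uniformly bounded distance from a block in $\mathcal B_\ell$. On the other hand, a point within distance $\rho$ both of $B^\phi$ and of a block in $\mathcal B_{\ell'}$ is within distance $\rho$ of $\ell'$, because $\ell'$ separates these two blocks. Hence $\phi(\ell)$ lies in a uniform neighbourhood of $\ell'$. The same argument for a quasi-inverse gives the other inclusion.
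\end{proof}

\subsection{The commutation graph}

Let $\E$ be the graph whose vertices are the conjugates in $G$ of the elements of $T$, two distinct vertices being adjacent if they commute. The vertices $ava^{-1}$, with $a\in A$ and $v$ a vertex of $\Delta$, span a subgraph $\Delta^e$. This is the extension graph of $\Delta$ in the sense of \cite{KK}. Since $V$ is malnormal, $\E$ is the disjoint union of the graphs $g\Delta^eg^{-1}$ over $gV\in G/V$.

For a set $U$ of vertices of $\Delta$ let $A_U\leqslant A$ be the subgroup it generates, and let $\st(v)$ consist of $v$ and its neighbours. We use the following standard facts: $A_U$ is a retract of $A$, we have $A_U\cap A_{U'}=A_{U\cap U'}$, the centraliser of $v$ in $A$ is $A_{\st(v)}$ \cite{Ser}, and roots in $A$ are unique, since $A$ is residually torsion-free nilpotent \cite{DK}. Distinct vertices of $\Delta$ are not conjugate in $A$, the group $Q$ acts freely on them, and $V$ is malnormal. Hence the centraliser $C_G(v)$ is also equal to $A_{\st(v)}$, and distinct elements of $T$ are not conjugate in $G$.

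\begin{lem}\label{l:ext}
The graph $\Delta^e$ has girth $6n$, and each of its cycles of length $6n$ lies in $a\Delta a^{-1}$ for some $a\in A$. For $a\neq1$ the graphs $\Delta$ and $a\Delta a^{-1}$ do not share an embedded path of length $3$.
\end{lem}

\begin{proof}
The Cayley graph of $A$ is the $1$--skeleton of a $\CAT$ square complex. Label its edge $\{a,av\}$ by $ava^{-1}\in\Delta^e$. Edges dual to the same hyperplane have the same label, which we call the label of the hyperplane. For $p=ava^{-1}$ let $W(p)$ be the convex subcomplex spanned by $aA_{\st(v)}$. Its vertices are the elements $a'$ such that $p\in a'\Delta a'^{-1}$. We need three properties.
\begin{enumerate}[label=(\alph*)]
\item If $p$ and $p'$ commute, then $W(p)\cap W(p')\neq\emptyset$. Indeed, we may assume that $p=v$ is a vertex of $\Delta$, so that $p'=av'a^{-1}\in A_{\st(v)}$. Then $v'\in\st(v)$, and the image of $a$ under the retraction onto $A_{\st(v)}$ lies in both subcomplexes.
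\item The label of a hyperplane crossing $W(p)$ commutes with $p$, and every hyperplane labelled $p$ crosses $W(p)$. This is clear from the definitions.
\item If $W(p_1),\ldots,W(p_k)$ intersect pairwise, then by the Helly property they have a common vertex $a$. So all $p_i$ lie in the induced subgraph $a\Delta a^{-1}$.
\end{enumerate}
By (a) and (c) there are no triangles in $\Delta^e$.

Next we show that two non-commuting vertices $p,p'$ have at most one common neighbour. If $W(p)$ meets $W(p')$, we may assume that $p,p'\in\Delta$. A common neighbour then lies in $A_{\st(p)\cap\st(p')}$. This group is trivial or generated by one vertex of $\Delta$, so it contains at most one vertex of $\Delta^e$. If $W(p)$ and $W(p')$ are disjoint, take a shortest edge path from $W(p)$ to $W(p')$. We may assume that it starts at $1$. Then $p\in\Delta$, the first edge has a label $q\in\Delta\setminus\st(p)$, and the dual hyperplane separates $W(p)$ from $W(p')$. By (a) and (b), a common neighbour of $p$ and $p'$ commutes with $q$. So it lies in $A_{\st(p)\cap\st(q)}$, and we conclude as before.

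Now let $\omega$ be a shortest cycle in $\Delta^e$. It is isometrically embedded. Suppose that $W(p)$ and $W(p')$ are disjoint for some $p,p'\in\omega$, and let $q$ be the label of a hyperplane separating them. By (a), each of the two arcs of $\omega$ between $p$ and $p'$ has an interior vertex whose subcomplex is crossed by this hyperplane. Call these vertices $p_1$ and $p_2$. They are distinct and non-adjacent, and both commute with $q$. So $q$ is a common neighbour of $p_1$ and $p_2$. They are then at distance $2$ along $\omega$, and the vertex between them is $p$ or $p'$. By the previous paragraph $q\in\{p,p'\}$, which contradicts (b). Hence (c) applies, and $\omega$ lies in a conjugate of $\Delta$.

Finally, if $\Delta$ and $a\Delta a^{-1}$ share an embedded path of length $3$ with ends $v,v'$, then $a\in A_{\st(v)}\cap A_{\st(v')}=\{1\}$.
\end{proof}

Call the cycles of length $6n$ in $\E$ \emph{faces}. Fix a face $\omega_1$ of $\Delta$ and put $\omega_g=g\omega_1g^{-1}$ for $g\in G$.

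\begin{cor}\label{c:faces}
The map $g\mapsto\omega_g$ is a bijection from $G$ to the set of faces of $\E$. The resulting action of $\Aut(\E)$ on the set $G$ permutes the left cosets of $Q$.
\end{cor}

\begin{proof}
By Lemma~\ref{l:ext} every face lies in $g\Delta g^{-1}$ for exactly one coset $gQ$, and $Q$ acts freely and transitively on the faces of $\Delta$. By Lemmas~\ref{l:ext} and~\ref{l:faces} we have $gQ=g'Q$ if and only if $\omega_g$ and $\omega_{g'}$ are joined by a sequence of faces in which consecutive ones share a path of length $3$.
\end{proof}

\begin{prop}\label{p:induced}
Every quasi-isometry $\phi\colon G\to G$ induces an automorphism $\phi_*$ of $\E$. This assignment respects composition, and quasi-isometries at finite distance induce the same automorphism. If $\phi_*(\omega_g)=\omega_{g'}$, then $d(\phi(g),g')$ is bounded in terms of the constants of $\phi$.
\end{prop}

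\begin{proof}
The \emph{label} of the standard line $g\langle v\rangle$ is the vertex $p=gvg^{-1}$ of $\E$. This line equals $\langle p\rangle g$, and the union of all standard lines labelled $p$ is $P(p)=C_G(p)g$. These two sets are at finite Hausdorff distance from $\langle p\rangle$ and $C_G(p)$ respectively.

Suppose that two standard lines, with labels $p$ and $p'$, are at finite Hausdorff distance. Then $p^i=p'^j$ for some non-zero $i,j$. By malnormality $p$ and $p'$ lie in the same conjugate of $A$. Its abelianisation shows that $i=j$, and uniqueness of roots gives $p=p'$. Conversely, lines with the same label are at finite Hausdorff distance. Hence, by Proposition~\ref{p:lines}, the map $\phi$ induces a permutation $\phi_*$ of the vertices of $\E$. It has the stated formal properties, and
\begin{equation}\label{e:P}
\phi(P(p))\subset N_\kappa\big(P(\phi_*p)\big).
\end{equation}

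A line labelled $p'$ lies in a bounded neighbourhood of $P(p)$ if and only if a non-zero power of $p'$ commutes with $p$. By malnormality and uniqueness of roots, this holds if and only if $p'$ commutes with $p$. Applying \eqref{e:P} to $\phi$ and to a quasi-inverse we conclude that $\phi_*\in\Aut(\E)$.

For a face $\omega$ let $Z_\rho(\omega)=\bigcap_{p\in\omega}N_\rho(P(p))$, so that $Z_\rho(\omega_g)=gZ_\rho(\omega_1)$. Two vertices of $\omega_1$ at distance $3$ have centralisers with trivial intersection, so $Z_\rho(\omega_1)$ is finite for every $\rho$. Fix $\rho$ with $1\in Z_\rho(\omega_1)$. Then $g\in Z_\rho(\omega_g)$, and \eqref{e:P} gives
\[\phi(g)\in Z_{\rho'}(\omega_{g'})=g'Z_{\rho'}(\omega_1),\]
where $\rho'$ depends only on the constants of $\phi$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{t:rigid}]
Let $\psi\colon G'\to G$ be a quasi-isometry with quasi-inverse $\bar\psi$. For $k\in G'$ the maps $g\mapsto\psi(k\bar\psi(g))$ are quasi-isometries of $G$ with uniform constants. By Proposition~\ref{p:induced} they define an action of $G'$ on $\E$. By Corollary~\ref{c:faces} we get an action $(k,g)\mapsto k\cdot g$ on the set $G$, which permutes the left cosets of $Q$, and the distance between $k\cdot g$ and $\psi(k\bar\psi(g))$ is uniformly bounded. It follows that this action has finite stabilisers. Taking $k=\bar\psi(g)^{-1}$ we see that every orbit meets a fixed ball, so there are finitely many orbits.

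Let $K\leqslant G'$ be the stabiliser of the coset $Q$. An element of $G'$ that maps one point of $Q$ to another belongs to $K$. Hence $K$ acts on the set of faces of $\Delta$ with finite stabilisers and finitely many orbits. It preserves their union $\Delta$, and the homomorphism $K\to\Aut(\Delta)$ has finite kernel. By Lemma~\ref{l:faces} the group $\Aut(\Delta)$ acts on the faces with finite stabilisers, so the image of $K$ has finite index in $\Aut(\Delta)$. The preimage in $K$ of $Q\leqslant\Aut(\Delta)$ is the required subgroup.
\end{proof}

\begin{tw}\label{t:embed}
Let $G_0$ have a finite $C(6)$ \textup{(}respectively $C(4)$--$T(4)$\textup{)} presentation without proper powers. Then $G_0$ embeds into a group $G^+$ with a presentation of the same kind, such that every finitely generated group quasi-isometric to $G^+$ has a subgroup that maps with finite kernel onto a finite-index subgroup of $G_0$.
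\end{tw}

\begin{proof}
In the $C(4)$--$T(4)$ case let $G^+=G$ and use Proposition~\ref{p:Gc4}. In the $C(6)$ case, Proposition~\ref{p:Gc6} and Remark~\ref{r:marks}(2) give a finite $C(6)$ presentation of $G^+=G*F$, where $F$ is free. Since $G$ is one-ended, a finitely generated group quasi-isometric to $G*F$ splits over finite subgroups with a vertex group quasi-isometric to $G$ \cite[Theorem 0.4]{PW}.

In both cases Theorem~\ref{t:rigid} provides, in every finitely generated group quasi-isometric to $G^+$, a subgroup mapping with finite kernel onto a finite-index subgroup $Q'$ of $Q$. By Lemma~\ref{l:Q}(ii) we have $G_0\leqslant Q$, and we take the preimage of $Q'\cap G_0$.
\end{proof}

\begin{cor}\label{c:main}
There exist a group with a finite $C(6)$ presentation and a group with a finite $C(4)$--$T(4)$ presentation, neither of which is quasi-isometric to a finitely generated group acting properly by semisimple isometries on a $\CAT$ space. The first of them is systolic.
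\end{cor}

\begin{proof}
Apply Theorem~\ref{t:embed} to the $C(6)$ presentation of $G_2*F$ given by Theorem~\ref{t:c6} and Remark~\ref{r:marks}(2), and to the presentation of $G_1$ in Proposition~\ref{p:c4}. A finitely generated group quasi-isometric to one of the resulting groups has a subgroup that maps with finite kernel onto a finite-index subgroup of $G_2$ or $G_1$. By Corollary~\ref{c:virtual} it has no proper action by semisimple isometries on a $\CAT$ space. Finally, a group acting geometrically on a simply connected $C(6)$ complex is systolic by \cite{Wise} or \cite[Theorem F]{OP}.
\end{proof}

\end{document}
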